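# Scheduling Precedence-Constrained Jobs on Hierarchical and General Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study makespan minimization for $n$ precedence-constrained jobs on $m$ unrelated machines, where the communication delay between two machines is their distance in a metric. Let $N=n+m$, let $\Delta$ be the diameter, and let $\mathrm{OPT}$ be the optimal makespan when jobs may be duplicated. For every metric we compute a schedule without duplication of makespan $\alpha(\mathrm{OPT}+\Delta)$, with $\alpha=O(N^\varepsilon)$ in polynomial time and $\alpha=2^{O(\sqrt{\log N\log\log N})}$ in quasi-polynomial time. If the machines fall into $K$ symmetry classes, we achieve $\alpha=O(K^3\log^{11}N)$ in polynomial time. This factor is polylogarithmic for regular hierarchies, tori and hypercubes.

We also prove nearly matching hardness. Unless NP has randomized quasi-polynomial algorithms, scheduling without duplication is hard to approximate within $2^{\Omega(\sqrt{\log N})}$, and within $K^{\Omega(1)}$, even for unit jobs on identical machines in a hierarchically well-separated metric. With duplication it is hard within $2^{(\log N)^{1/3-\delta}}$ for every $\delta>0$. Finally, we show that the largest factor by which duplication shortens a schedule is $2^{\tilde\Theta(\sqrt{\log N})}$.

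## 1 Introduction

In a datacenter, a result travels quickly between two devices of one server, more slowly between servers of one rack, and more slowly still between racks. A scheduler for dependent jobs must therefore trade parallelism against communication at many scales at once.

Approximation algorithms for this task have mostly assumed one delay between all pairs of machines. Maiti, Rajaraman, Stalfa, Svitkina and Vijayaraghavan [MRSSV] gave polylogarithmic guarantees in that model for related machines, with and without job duplication. They named more general delays as the main direction left open, and asked in particular for algorithms on hierarchically well-separated trees (HSTs). Rajaraman, Stalfa and Yang [RSY] later handled delays that are sums of a sender term and a receiver term. Delays that depend on the pair of machines remained open.

We give algorithms for all metric delays and determine how the achievable guarantee depends on the network.

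### 1.1 Our results and techniques

Write $\mathrm{OPT}$ for the optimal makespan with duplication and $\mathrm{OPT}_{\rm nd}\ge\mathrm{OPT}$ for the optimum without it. Our algorithms never duplicate jobs but are compared with $\mathrm{OPT}$, so they apply to both models.

**Arbitrary networks.** The first result makes no assumption about the metric or the processing times.

> **Theorem 1 (Makespan approximation).** For every integer $1\le D\le\log N$, a randomized algorithm computes a no-duplication schedule of makespan
> $$N^{2/D}(\log N)^{O(D)}(\mathrm{OPT}+\Delta)$$
> in expected time $N^{O(D)}$ times a polynomial in the input length. The term $\Delta$ can be dropped if the DAG has a single sink. On an HST, $\mathrm{OPT}+\Delta$ can be replaced by $\mathrm{OPT}_{\rm nd}$.

Constant $D$ gives the factor $O(N^\varepsilon)$. Taking $D\approx\sqrt{\log N/\log\log N}$ gives $2^{O(\sqrt{\log N\log\log N})}$. The term $\Delta$ corresponds to the additive delay in [MRSSV, RSY].

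**Networks with few kinds of machines.** Call a partition of the machines *equitable* if any two machines of one class have the same processing times and, for every $r$, see the same number of machines of each class within distance $r$. The orbits of the network's symmetries form such a partition. One class suffices for identical machines on a torus, a hypercube, or a hierarchy with uniform branching at each level. The model of [MRSSV] needs one class per speed.

> **Theorem 2 (Polylogarithmic approximation).** Given an equitable partition with $K$ classes, a randomized algorithm computes, in expected polynomial time, a no-duplication schedule of makespan $O(K^3\log^{11}N)(\mathrm{OPT}+\Delta)$.

**Hardness.** Irregular hierarchies are much harder than regular ones.

> **Theorem 3 (Hardness on hierarchies).** Consider unit jobs on identical machines in an HST, and the task of finding a schedule of makespan at most $\alpha\cdot(\text{optimum}+\Delta)$. The task is NP-hard for every constant $\alpha$, with or without duplication. Unless NP has randomized quasi-polynomial algorithms, no randomized quasi-polynomial algorithm achieves
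>
> (a) $\alpha=2^{c\sqrt{\log N}}$ or $\alpha=K^c(\log N)^{O(1)}$ without duplication, for an absolute constant $c>0$;
>
> (b) $\alpha=2^{(\log N)^{1/3-\delta}}$ with duplication, for any $\delta>0$.

Under this assumption, the best ratio achievable in quasi-polynomial time on HSTs without duplication is therefore $2^{\tilde\Theta(\sqrt{\log N})}$. The two bounds differ by a factor $O(\sqrt{\log\log N})$ in the exponent.

**Bounding the duplication advantage.** Under a uniform delay, duplication gains at most a polylogarithmic factor [MRSSV]. In a hierarchy it can gain far more.

> **Theorem 4 (Duplication advantage).** Every instance satisfies $\mathrm{OPT}_{\rm nd}\le 2^{O(\sqrt{\log N\log\log N})}(\mathrm{OPT}+\Delta)$. There are arbitrarily large HST instances with unit jobs and identical machines for which $\mathrm{OPT}_{\rm nd}\ge 2^{\Omega(\sqrt{\log N})}(\mathrm{OPT}+\Delta)$.

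### 1.2 Related work

**Uniform delays.** With duplication, Papadimitriou and Yannakakis [PY] gave a 2-approximation for unboundedly many machines. Lepère and Rapine [LR] gave an asymptotic $O(\log\rho/\log\log\rho)$-approximation for unit jobs, identical machines and delay $\rho$. Further polylogarithmic guarantees are due to [MRSSV] and to Davies et al. [DKRTZ]. Our algorithms follow these papers in cutting the time axis of an LP solution into bands.

**Non-uniform delays.** The closest algorithmic work is [RSY], which obtains makespan $\mathrm{polylog}(n)(\mathrm{OPT}+\rho_{\max})$ for unit jobs and additive delays. That model includes certain two-level hierarchies. It also allows job-dependent delays, which ours does not. For paths and rings of processors, hardness $4/3$ is known [BCGK]. We know of no earlier subpolynomial guarantee for hierarchies of unbounded depth, and no earlier superconstant hardness for identical machines with machine-pair delays.

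**Unrelated machines.** Kumar et al. [KMPS] treat forest precedence constraints without delays. Known hardness for job-dependent delays [DKRSTZ, GRT] goes through the problem in which each job has one eligible machine. That problem was conjectured in [DKRSTZ] to be NP-hard to approximate within some $n^\varepsilon$. The zero-delay case of Theorem 1 contradicts the conjecture unless P = NP.

## 2 Problem formulation and notation

An instance consists of a set $V$ of $n$ jobs with a partial order $\prec$, a set $M$ of $m$ machines, processing times $p_{vi}\in\mathbb Q_{>0}\cup\{\infty\}$, and a metric $\rho$ on $M$. Distinct machines may be at distance zero. In an HST the machines are the leaves of a tree, the distance between two leaves is the label of their lowest common ancestor, and labels drop by a factor of at least 2 from parent to child.

A *schedule* runs at least one copy of each job, and at most one on each machine. Copies run without preemption and do not overlap on a machine. If a copy $(v,i)$ starts at time $s$ and $u\prec v$, then some copy $(u,j)$ must satisfy $\mathrm{end}(u,j)+\rho(j,i)\le s$. By the triangle inequality, it is enough to check this along the edges of the DAG. A *no-duplication* schedule has one copy of each job. Subsets of $V$ carry the induced order, so deleting jobs from a schedule leaves a schedule.

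| Symbol | Meaning |
|---|---|
| $L$ | $\lceil\log N\rceil$, with logarithms to base 2 and $n,m\ge2$ |
| $B(c,r)$ | the machines within distance $r$ of $c$ |
| $(a,b]$ | the *interval* $\{v: a\prec v\preceq b\}$ |

## 3 Overview of the results and techniques

### 3.1 Approximation algorithms

If $a\prec b$ finish at most $h$ apart, then the whole interval $(a,b]$ is executed in time $h$ inside a ball of radius $h$. This event depends on only two completion times, so a linear program can control its probability. We show that any partial order splits into $O(\log^2n)$ phases of independent clusters, each of which is a single job or lies in an interval.

For Theorem 1 we cut time into bands, cluster each band, and schedule the clusters recursively. Each of the $D$ levels multiplies the makespan by a polylogarithmic factor.

For Theorem 2 we make the losses add up instead. One time function defines clusters at all scales. Each cluster takes a random step away from its parent, in both space and time, and symmetry ensures that these steps spread the load evenly. To compare with schedules that duplicate jobs, we use a random Lipschitz potential on the machines to select one copy of each job consistently.

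### 3.2 Hardness and the duplication advantage

The lower bounds show that losses can multiply in an irregular hierarchy. Our gadget is a grid in which steps in direction $j$ are slow in branch $j$ of the network. Whichever branch executes a grid point, some step from that point is slow. This gives a constant gap that survives many switches between branches. We replace every step by smaller copies of the gadget. After $D$ levels the gap is $2^{\Omega(D)}$ and the size is $2^{O(D^2)}$.

## 4 Approximation Algorithm for Arbitrary Networks

### 4.1 Preprocessing the Instance

**Lemma 4.1 (Polynomial time horizon).** Let $H=3nm$. We may assume that all delays and finite processing times are integers at most $H$, and that $\mathrm{OPT}\le H$. A schedule of makespan $\alpha H$ then gives makespan at most $6\alpha(\mathrm{OPT}+\Delta)$ in the original instance.

*Proof.* Let $p^*=\max_v\min_ip_{vi}$. Then $p^*+\Delta\le\mathrm{OPT}+\Delta\le n(p^*+\Delta)$. So one of $O(\log n)$ guesses $T\ge\Delta$ satisfies $\mathrm{OPT}+\Delta\le T\le2(\mathrm{OPT}+\Delta)$.

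Take $T/(nm)$ as the unit of time and round all data up. This preserves the triangle inequality and equitable partitions. Keep the machine orders and data dependencies of an optimal schedule. A critical path contains at most $nm$ copies, and each gains at most two units, so the makespan is at most $H$. Replace processing times above $H$ by $\infty$.

Our rounding procedures need only a feasible LP solution. We therefore try all guesses, discard those with an infeasible LP, and return the best schedule. ∎

### 4.2 Partitioning Jobs into Clusters

The *cone* of a copy $(b,c)$ is the set of copies $(v,i)$ with $v\preceq b$ and $\mathrm{end}(v,i)+\rho(i,c)\le\mathrm{end}(b,c)$.

**Lemma 4.2 (Intervals are executed locally).** In any schedule, the cone of $(b,c)$ is a schedule of $\{v:v\preceq b\}$. Let $t_v$ be the first completion time of $v$, let $(b,c)$ attain $t_b$, and let $a\prec b$. Then the copies of jobs of $(a,b]$ in this cone run during $[t_a,t_b]$, at distance less than $t_b-t_a$ from $c$.

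*Proof.* If $(v,i)$ is in the cone and $(u,j)$ supplies it with a predecessor $u$, then $(u,j)$ is in the cone by the triangle inequality. Every copy of a successor of $a$ starts no earlier than $t_a$ and ends strictly later. The definition of the cone now gives both bounds. ∎

A *layering* partitions the jobs into *clusters* and gives each cluster a *phase* in $\{0,1,\dots\}$. Whenever $u\prec v$ lie in different clusters, the phase of $u$ must be smaller than that of $v$. We construct layerings from least elements of reachability sets in a random order, an idea used by Cohen [Co] and related to random pivoting for reachability [Fi].

**Lemma 4.3 (Layering by intervals).** Let $t:V\to[0,T]$ be nondecreasing along $\prec$, and let $h>0$. In expected polynomial time we can find a layering with at most $(T/h+1)\Phi$ phases, where $\Phi=O(L^2)$, in which every cluster is a singleton or lies in an interval $(a,b]$ with $t_b-t_a<h$.

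*Proof.* Split the jobs into bands according to $\lfloor t_v/h\rfloor$. It suffices to layer each band with $\Phi$ phases.

The minimal jobs of the band become singletons in phase 0. For every other job $v$ of the band, let $A_v$ and $A'_v$ be the sets of jobs $u$ in the band with $u\prec v$ and $u\succeq v$, respectively. Order the band at random, and let $a(v)$ and $b(v)$ be the first elements of $A_v$ and $A'_v$. Then $v\in(a(v),b(v)]$.

Let $\phi(v)$ be one plus the maximum number of times the pair $(a(\cdot),b(\cdot))$ changes along a chain of non-minimal jobs of the band ending at $v$. Jobs with equal $(a,b,\phi)$ form a cluster in phase $\phi$. This is a layering.

It remains to bound $\phi$. Let $q=\lceil2\log n\rceil+2$. If $u\prec v$ and $|A_u|\ge|A_v|/2$, then $a(u)$ is among the first $q$ elements of $A_v$ except with probability $2^{-q}$. With probability at least $3/4$, this and the symmetric statement for $b$ hold for all pairs. We resample until they do.

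Split any chain into at most $\log n+1$ segments on which $\lfloor\log|A_v|\rfloor$ is constant. On each segment $a(\cdot)$ takes at most $q$ values. It never returns to an earlier value, because the sets $A_v$ grow. So it changes at most $q(\log n+1)$ times along the chain. The same holds for $b(\cdot)$. ∎

### 4.3 Linear Programming Relaxation

Let $R=\lceil H^{1/D}\rceil$ and $H_\ell=R^\ell$, so that $H\le H_D\le2^DH$. Let $U$ be $V$ or an interval, and let $c$ be a machine. We define a polytope $\mathcal P_\ell(U,c)$ that relaxes the schedules of $U$ on $B(c,H_\ell)$ with makespan at most $H_\ell$.

As in disjunctive programming [Ba], $y\in\lambda\mathcal P$ denotes the system defining $\mathcal P$, with fresh auxiliary variables and all constant terms multiplied by $\lambda$. For $\lambda>0$ it says that $y/\lambda\in\mathcal P$. For $\lambda=0$ it says that $y=0$.

A vector $x\in[0,1]^{U\times M}$ belongs to $\mathcal P_\ell(U,c)$ if the following system has a solution. Here $a\prec b$ range over $U$, and (4)–(6) are omitted when $\ell=0$.

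$$\textstyle\sum_i x_{vi}\ge1,\qquad x_{vi}=0\ \text{ if }\rho(c,i)>H_\ell\text{ or }p_{vi}>H_\ell\tag1$$
$$\textstyle\sum_v p_{vi}x_{vi}\le H_\ell\qquad\forall i\tag2$$
$$1\le t_v\le H_\ell,\qquad t_b\ge t_a+1\tag3$$
$$0\le\lambda^{abj}\le1,\qquad y^{abj}\in\lambda^{abj}\,\mathcal P_{\ell-1}((a,b],j)\qquad\forall j\in M\tag4$$
$$\textstyle\sum_j y^{abj}_{vi}\le x_{vi}\qquad\forall v\in(a,b],\ i\in M\tag5$$
$$\textstyle\sum_j\lambda^{abj}\ge1-(t_b-t_a)/H_{\ell-1}\tag6$$

The expanded system for $\mathcal P_D(V,c)$ has size $N^{O(D)}$.

**Lemma 4.4 (The relaxation is valid).** Take a schedule of $U$ on $B(c,H_\ell)$ with makespan at most $H_\ell$, and let $x_{vi}$ indicate that it has a copy $(v,i)$. Then $x\in\mathcal P_\ell(U,c)$.

*Proof.* We use induction on $\ell$. Let $t_v$ be the first completion time of $v$. Constraints (1)–(3) hold. If $t_b-t_a>H_{\ell-1}$, set all variables of the pair $(a,b)$ to zero. Otherwise Lemma 4.2 gives a machine $j$ and a subset of the copies that schedules $(a,b]$ on $B(j,H_{\ell-1})$ within time $H_{\ell-1}$. Set $\lambda^{abj}=1$, let $y^{abj}$ indicate these copies, and set the variables of the other centers to zero. ∎

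### 4.4 Computing the Schedule

We merge schedules by random delays, following [LMR, SSW]. A *$g$-fold schedule* is defined like a no-duplication schedule with integer start times, except that a machine may run up to $g$ jobs at once. The next lemma adapts the flattening step of [SSW] to communication delays.

**Lemma 4.5 (Removing overlaps).** A $g$-fold schedule of makespan $\Lambda$ can be converted, in time polynomial in $N$ and $\Lambda$, into a 1-fold schedule with the same machine assignment and makespan $O(g\Lambda\log(2\Lambda))$.

*Proof.* If $v$ runs during $[s,s+p)$, choose a dyadic interval $I_v\subseteq[4s,4s+4p)$ whose length is in $[p,2p)$. On each machine, at most $g$ jobs choose the same interval.

Take $\kappa$ with $4\Lambda\le2^\kappa<8\Lambda$. Give each dyadic interval $I\subseteq[0,2^\kappa)$ of length at least one a block of $g|I|$ time units, and arrange the blocks in order of midpoints. Run the jobs with $I_v=I$ consecutively in the block of $I$. The total length is $g2^\kappa(\kappa+1)$.

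If $u\prec v$ run on machines $i$ and $j$, then at least $\rho(i,j)$ unit intervals lie between $I_u$ and $I_v$. Their blocks separate $u$ from $v$. ∎

Let $g=\Theta(L)$ be sufficiently large, and then let $\gamma$ be a sufficiently large integer constant. Put $\Lambda_{-1}=0$ and
$$\Lambda_\ell=\min\{3nH_\ell,\ (\gamma L^4)^{\ell+1}RH_\ell\}.$$

**Algorithm 1.** The input is $x\in\mathcal P_\ell(U,c)$ together with its auxiliary variables.

1. If $\ell=0$, then $U$ is an antichain by (3); make every job a singleton in phase 0. Otherwise apply Lemma 4.3 to $t$ with $h=H_{\ell-1}/2$.
2. Schedule the clusters independently. Place a singleton $\{v\}$ on machine $i$ with probability proportional to $x_{vi}$. For any other cluster $C\subseteq(a,b]$, choose $j$ with probability proportional to $\lambda^{abj}$, recurse on $y^{abj}/\lambda^{abj}$, and delete the jobs outside $C$.
3. Let $Z=\Lambda_{\ell-1}+4^\ell H_\ell$. Start each cluster of phase $f$ at time $4Zf$ plus an independent uniform offset from $\{0,\dots,Z-1\}$.
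4. If some machine runs more than $g$ jobs at once, return to step 2. Otherwise apply Lemma 4.5.
5. If the result is longer than $3nH_\ell$, keep its machine assignment and run the jobs one at a time in topological order, with gaps of $2H_\ell$.

### 4.5 Analysis

**Lemma 4.6 (Rounding guarantee).** Algorithm 1 returns a no-duplication schedule of $U$ with makespan at most $\Lambda_\ell$. It places $v$ on $i$ with probability at most $2\cdot4^\ell x_{vi}$.

*Proof.* We use induction on $\ell$. Fix the layering and consider one pass through steps 2 and 3. For a non-singleton cluster, (6) gives $\sum_j\lambda^{abj}\ge1/2$. By induction and (5),
$$\Pr[v\text{ is placed on }i]\le2\sum_j2\cdot4^{\ell-1}y^{abj}_{vi}\le4^\ell x_{vi}.$$
The same bound holds for singletons by (1).

In particular, only machines of $B(c,H_\ell)$ are used. Each cluster takes time at most $Z$, so consecutive phases are separated by at least $2Z\ge2H_\ell$. All precedence and delay requirements are therefore met.

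Fix a machine and a unit time slot. The clusters occupy it independently, and by (2) the expected number that do so is at most $4^\ell H_\ell/Z\le1$. This number exceeds $g$ with probability at most $1/g!$. There are $O(RZL^2)=N^{O(1)}$ slots, so a pass succeeds with probability at least $1/2$. Conditioning on success at most doubles the placement probabilities.

After step 4 the makespan is $O(L^4RZ)$. Moreover,
$$RZ\le\big((\gamma L^4)^\ell+4^\ell\big)RH_\ell\le2(\gamma L^4)^\ell RH_\ell.$$
Together with step 5, this gives makespan at most $\Lambda_\ell$. ∎

*Proof of Theorem 1.* By Lemmas 4.1 and 4.4, $\mathcal P_D(V,c)$ is nonempty for any $c$. Find a point in it and apply Algorithm 1. Each call makes at most $2n$ recursive calls in expectation. Since $H\le N^2$, we have $\Lambda_D\le N^{2/D}(\log N)^{O(D)}H$.

To remove $\Delta$, guess $T$ within a factor 2 of the optimum alone, which takes polynomially many guesses. If the DAG has a single sink, the cone of its first copy lies in a ball of radius $H$. So $\mathcal P_D(V,c)$ is nonempty for some $c$.

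On an HST without duplication, each weakly connected component $U$ of the DAG runs inside a ball of radius $\mathrm{OPT}_{\rm nd}$, by the ultrametric inequality. Hence the system
$$y^{Uc}\in\lambda^{Uc}\mathcal P_D(U,c),\qquad\lambda\ge0,\qquad\sum_c\lambda^{Uc}=1,\qquad\sum_{U,c,v}p_{vi}y^{Uc}_{vi}\le H$$
is feasible. Apply steps 2–4 to a single phase whose clusters are the components, with $Z=\Lambda_D+2\cdot4^DH$. The components do not communicate, so the same analysis gives makespan $O(L^2Z)$. ∎

## 5 Polylogarithmic Approximation for Symmetric Networks

Let $M_1,\dots,M_K$ be the classes, and let $p_{vk}$ be the processing time of $v$ on class $k$. We apply Lemma 4.1 throughout.

Join two classes if they contain machines within distance $r$ of each other, and call the connected components *$r$-groups*. If $k$ and $k'$ are in one $r$-group, equitability implies that every machine of $M_k$ is within distance $(K-1)r$ of $M_{k'}$.

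Let $\mu_k(r)=|B(j,2r)\cap M_k|$ for $j\in M_k$. Every ball of radius $r$ contains at most $\mu_k(r)$ machines of class $k$. Finally, set
$$J=\lceil\log H\rceil+1,\qquad\varepsilon=\frac1{8KJ},\qquad r_\ell=\frac{2^\ell}\varepsilon,\qquad\beta=\Big\lceil\frac{8J^2}\varepsilon\ln\frac{2Jm}\varepsilon\Big\rceil=O(KL^4).$$

### 5.1 A Random Potential

The next lemma uses the exponential shifts of Miller, Peng and Xu [MPX] at all scales at once.

**Lemma 5.1 (Sharp minima).** There is a random 1-Lipschitz function $\psi:M\to[0,H]$ with the following property. For every fixed $f:M\to\mathbb R$, with probability at least $1-\varepsilon$, every minimizer $i$ of $F=f+\psi$ satisfies
$$\rho(i,j)\le\beta\,(F(j)-F(i))\qquad\forall j\in M.$$

*Proof.* Let $\eta=\varepsilon/(2J)$. For each $s\in\{0,\dots,J-1\}$, draw fresh independent exponential variables $(\xi_c)_{c\in M}$ with mean $\theta_s=2^{s-1}/\ln(m/\eta)$. Put $\psi_s(i)=\min_c(\rho(i,c)-\xi_c)$. Let $\psi$ be the average of the $\psi_s$, shifted to have minimum zero. The shift does not affect the claimed inequality, so we ignore it.

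Fix $s$ and condition on the other scales. Then $JF=f'+\psi_s$ for a fixed function $f'$. With $z_c=\min_i(f'(i)+\rho(i,c))$, the minimum of $JF$ equals $\min_c(z_c-\xi_c)$. Let $c^*$ attain it.

For every real $y$ we have $\Pr[\xi_c>y+\eta\theta_s]\ge e^{-\eta}\Pr[\xi_c>y]$. Apply this to each $c$ with the other variables fixed, and sum over $c$. It follows that, with probability at least $1-\eta$, the center $c^*$ beats all others by more than $\eta\theta_s$. Also, with probability at least $1-\eta$, all $\xi_c$ are below $2^{s-1}$.

Suppose both events hold, and let $JF(j)$ be within $\eta\theta_s$ of the minimum. Then $\psi_s(j)$ is attained at $c^*$. Since $\psi_s(j)\le-\xi_j\le0$, we get $\rho(j,c^*)\le\xi_{c^*}<2^{s-1}$. This applies to the minimizer $i$ as well. Therefore $2^s\le\rho(i,j)<2^{s+1}$ implies
$$F(j)-F(i)>\eta\theta_s/J\ge\rho(i,j)/\beta.$$
A union bound over $s$ completes the proof. ∎

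### 5.2 Linear Programming Relaxation

The variables are $t_v$ and $x_{vk}\ge0$, with $x_{vk}=0$ when $p_{vk}=\infty$. Write $x_v(\Gamma)=\sum_{k\in\Gamma}x_{vk}$. The constraints range over all $a\prec b$, all $r\in\{r_0,\dots,r_{J-1}\}$, all $r$-groups $\Gamma$ and all classes $k$.

$$\textstyle\sum_kx_{vk}=1,\qquad\sum_vp_{vk}x_{vk}\le H|M_k|\tag7$$
$$\textstyle\sum_kp_{vk}x_{vk}\le t_v\le2\beta H,\qquad t_b-t_a\ge\sum_kp_{bk}x_{bk}\tag8$$
$$|x_a(\Gamma)-x_b(\Gamma)|\le\varepsilon+(t_b-t_a)/r\tag9$$
$$\textstyle\sum_{v\in(a,b]}p_{vk}\max\{0,\ x_{vk}-\varepsilon-(t_b-t_a)/r\}\le r\,\mu_k(r)\tag{10}$$

Auxiliary variables for the maxima make this a linear program of polynomial size.

**Lemma 5.2 (The relaxation is valid).** System (7)–(10) is feasible.

*Proof.* Take a schedule of makespan at most $H$, possibly with duplication, and draw $\psi$. Shift all times on machine $i$ forward by $\psi(i)$. For each job $v$, select the copy $(v,i_v)$ with the least shifted completion time, and call that time $e_v$. Then $p_{v,i_v}\le e_v\le2H$.

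Let $\tau_v(i)=\min_j(\mathrm{end}(v,j)+\rho(j,i))$ be the unshifted time at which the result of $v$ reaches $i$. Because $\psi$ is 1-Lipschitz, $\tau_v+\psi$ has minimum $e_v$, attained at $i_v$. For $u\prec v$, the selected copy of $v$ starts no earlier than $\tau_u(i_v)$. Hence
$$e_v-p_{v,i_v}\ge\tau_u(i_v)+\psi(i_v)\ge e_u.\tag{11}$$
Call $u$ *sharp* if the event of Lemma 5.1 holds for $f=\tau_u$. By (11),
$$\rho(i_u,i_v)\le\beta(e_v-e_u)\quad\text{whenever $u$ is sharp and $u\preceq v$.}\tag{12}$$

Set $x_{vk}=\Pr[i_v\in M_k]$ and $t_v=\beta\,\mathbb E[e_v]$. Constraint (7) holds because the selected copies come from one schedule, and (8) follows from (11).

Fix $a\prec b$ and $r$, and let $\mathcal E$ be the event $\beta(e_b-e_a)\le r$. By Markov's inequality, $\mathcal E$ fails with probability at most $(t_b-t_a)/r$. If $\mathcal E$ holds and $a$ is sharp, then the classes of $i_a$ and $i_b$ are in one $r$-group. This proves (9).

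On $\mathcal E$, consider the selected copies of the sharp jobs in $(a,b]$. By (12) they lie in $B(i_b,r)$, and by (11) they run during the shifted window $[e_a,e_b]$. Their total processing time on class $k$ is thus at most $r\mu_k(r)$. The probability that $\mathcal E$ holds, $v$ is sharp and $i_v\in M_k$ is at least $x_{vk}-\varepsilon-(t_b-t_a)/r$. Taking expectations proves (10). ∎

### 5.3 Assigning Jobs to Classes

Fix any feasible solution. For each $\ell<J$, apply Lemma 4.3 to $t$ with $h=2^\ell$, and let $\phi_\ell(v)$ be the resulting phase of $v$.

A *cell of level $\ell$* is a nonempty intersection of one cluster from each of the layerings $\ell,\dots,J-1$. The cells form a tree, whose root is $V$ at level $J$. Cells of level 0 are singletons, because $t_b-t_a\ge1$ whenever $a\prec b$.

**Lemma 5.3 (Class assignment).** We can give every cell $C$ of level $\ell$ an $r_\ell$-group $\Gamma(C)$ and a class $k(C)\in\Gamma(C)$ so that the following hold. Write $k(v)$ for the class of the leaf $\{v\}$, and put $p_v=p_{v,k(v)}$.

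1. $\Gamma(C')\subseteq\Gamma(C)$ for every child $C'$ of $C$.
2. $x_{v,k(v)}\ge1/(2K)$ for every job $v$.
3. If $|C|>1$, then $\sum_{v\in C:\,k(v)=k}p_v\le4Kr_\ell\,\mu_k(r_\ell)$ for every $k$.

*Proof.* We work down the tree and maintain
$$x_v(\Gamma(C))\ge|\Gamma(C)|\big(1/K-4\varepsilon(J-\ell)\big)\qquad\forall v\in C.$$
The root receives the set of all classes, which is an $r_J$-group because $r_J\ge H$.

A non-singleton cell of level $\ell<J$ lies in some $(a,b]$ with $t_b-t_a<\varepsilon r_\ell$. Compare each of its jobs with $b$ using (9). For every $r_\ell$-group $\Gamma$, the values $x_v(\Gamma)$ then vary by at most $4\varepsilon$ over the cell.

Given a cell $C$, fix one job $v\in C$. Among the $r_\ell$-groups that partition the parent's group, choose one maximizing $x_v(\Gamma)/|\Gamma|$. This preserves the invariant. At a leaf, take the class in the group with the largest $x_{vk}$, which gives part 2. At other cells, take any class in the group.

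For $\ell<J$, part 3 follows from (10), since $1/(2K)-2\varepsilon\ge1/(4K)$. At the root it follows from (7), since $\mu_k(r_J)=|M_k|$. ∎

### 5.4 Computing the Schedule

**Algorithm 2.**

1. Give the root an arbitrary *anchor* machine in its class.
2. Process the tree from the top. Let $C$ have level $\ell$ and anchor $c$. Each child $C'$ independently draws an anchor uniformly from $M_{k(C')}\cap B(c,2Kr_\ell)$, and an independent *offset* uniformly from $\{0,\dots,4Kr_\ell-1\}$.
3. Let $o_\ell(v)$ be the offset of the level-$\ell$ cell containing $v$. Run $v$ on the anchor of its leaf so that it completes at time
$$\lceil2Kt_v\rceil+\sum_{\ell=0}^{J-1}\big(16Kr_{\ell+1}\,\phi_\ell(v)+o_\ell(v)\big).$$

The set in step 2 is nonempty because $k(C)$ and $k(C')$ both lie in $\Gamma(C)$.

### 5.5 Analysis

**Lemma 5.4 (Delays and length).** Algorithm 2 meets all precedence and delay requirements, and its makespan is $O(K^3L^8)H$.

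*Proof.* By (8) and Lemma 5.3, start times are nonnegative, and $\lceil2Kt_v\rceil-\lceil2Kt_u\rceil\ge p_v$ for $u\prec v$.

Let $\ell$ be the highest level at which $u\prec v$ lie in different cells. Then $\phi_\ell(v)>\phi_\ell(u)$, and no other phase is smaller for $v$ than for $u$. The phase terms therefore contribute a gap of at least $16Kr_{\ell+1}$. The two jobs share their offsets above level $\ell$, and the other offsets of $u$ sum to at most $8Kr_{\ell+1}$. Both machines are within $4Kr_{\ell+1}$ of their common anchor at level $\ell+1$, so the remaining gap covers the delay.

Since $\phi_\ell\le(2\beta H/2^\ell+1)\Phi$, the makespan is $O(JK\beta H\Phi/\varepsilon)=O(K^3L^8)H$. ∎

Fix a machine $i\in M_k$ and a unit time slot. Let $X_C$ be the number of jobs of $C$ that occupy $i$ in this slot. Let $Y_C$ be the expectation of $X_C$ given the random choices of $C$ and its ancestors.

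**Lemma 5.5 (No cell is concentrated).** $Y_C\le1$ for every cell $C$.

*Proof.* This is clear for singletons. Otherwise let $C$ have level $\ell$ and anchor $c$, and put $r=r_\ell$. Take $v\in C$ with $k(v)=k$, and let $k'$ be the class of the child of $C$ containing $v$.

Choose $j\in M_k$ within distance $(K-1)r$ of $c$. The bipartite graph joining machines of $M_k$ and $M_{k'}$ at distance at most $(K-1)r$ is biregular with positive degrees. So the neighbors of $B(j,2r)\cap M_k$ make up at least a $\mu_k(r)/|M_k|$ fraction of $M_{k'}$. They all lie in $B(c,2Kr)$.

The distribution of the child's anchor is therefore pointwise at most $|M_k|/\mu_k(r)$ times the uniform distribution on $M_{k'}$. Each later step is a random-walk step in a biregular graph, and so maps the uniform distribution on one class to that on the next. Hence $v$ lands on $i$ with probability at most $1/\mu_k(r)$.

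Given all other choices, at most $p_v$ of the $4Kr$ values of the child's offset make $v$ occupy the slot. Summing over $v$ and using part 3 of Lemma 5.3 gives $Y_C\le1$. ∎

**Lemma 5.6 (Overlap bound).** $\Pr[X_V\ge g]\le e^{1-g/(J+1)}$ for every $g$.

*Proof.* Let $\omega_\ell=1/(J+1-\ell)$, so that $e^{\omega_{\ell-1}}-1\le\omega_\ell$. For $C$ of level $\ell$, we claim that the expectation of $e^{\omega_0X_C}$, given the choices of $C$ and its ancestors, is at most $e^{\omega_\ell Y_C}$.

At level 0 we have $X_C=Y_C$. At higher levels, the subtrees of the children $C'$ are conditionally independent. By induction, Lemma 5.5 and convexity, the conditional expectation is at most
$$\prod_{C'}\mathbb E\,e^{\omega_{\ell-1}Y_{C'}}\le\prod_{C'}\big(1+(e^{\omega_{\ell-1}}-1)\,\mathbb E\,Y_{C'}\big)\le e^{\omega_\ell Y_C}.$$
At the root this is at most $e$. Apply Markov's inequality. ∎

*Proof of Theorem 2.* By a union bound over machines and slots, Algorithm 2 produces an $O(L^2)$-fold schedule with probability at least $1/2$. Repeat until it does, and apply Lemma 4.5. By Lemma 5.4 the final makespan is $O(K^3L^{11})H$. ∎

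## 6 Hardness on Hierarchical Networks

All jobs now have unit length, and all machines are identical. A DAG *needs time $\lambda$* on a set of machines if every schedule on that set has makespan at least $\lambda$. Lemma 4.2 gives two rules, each valid with or without duplication.

* **Series.** Suppose that each DAG in a sequence has a single sink, which precedes all jobs of the next DAG. Then the times they need add up.
* **Confinement.** Suppose that the machines split into parts at mutual distance at least $\lambda$. If a DAG with a single sink needs time $\lambda$ on each part, then it needs time $\lambda$ on their union. Indeed, in a shorter schedule the cone of the sink would lie in one part.

### 6.1 Tasks and pools

We first build sub-DAGs that are fast on only one kind of subnetwork. Mismatched time scales play a similar role in the job shop lower bounds of [MS].

Fix an integer $S\ge2$ and a set of at least two *types*. Encode each type $\tau$ as a binary word followed by its complement, giving bits $w_1(\tau),\dots,w_q(\tau)$. Put
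$$d_h(\tau)=S^{2h+w_h(\tau)}\quad(1\le h\le q),\qquad d_{q+1}(\tau)=Q=S^{2q+2}.$$
For any two types $\tau\ne\tau'$, some $h$ satisfies $d_h(\tau')=S\,d_h(\tau)$.

A *pool* of type $\tau$ consists of the $S^q$ leaves of a complete $S$-ary tree. Two leaves whose lowest common ancestor has height $h$ are at distance $d_h(\tau)$.

A *task* of type $\tau$ is a $q$-strand, defined recursively as follows.

* A 0-strand is a chain of $d_1(\tau)$ jobs.
* An $h$-block is a fork job, followed by $S$ parallel $(h-1)$-strands, followed by a join job.
* An $h$-strand is a series of $d_{h+1}(\tau)/d_h(\tau)$ $h$-blocks.

An $h$-block has at least $S^hd_h(\tau)$ jobs, and a task has $S^{O(q)}$ jobs.

**Lemma 6.1 (Tasks prefer their own pools).** A task of type $\tau$ can be run without duplication in time $4qQ$ on a pool of type $\tau$, and in time $4qSQ$ on any pool. On a union of pools of other types at mutual distance at least $Q$, each of its $q$-blocks needs time $S\,d_q(\tau)$, and the task needs time $SQ$.

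*Proof.* On a pool of type $\tau'$, run an $h$-strand on a subtree of height $h$. Put its forks and joins on one leaf, and the strands of each block on distinct child subtrees. The resulting times $s_h$ satisfy $s_0=d_1(\tau)$ and
$$\frac{s_h}{d_{h+1}(\tau)}\le\frac{s_{h-1}+3d_h(\tau')}{d_h(\tau)}.$$
Both upper bounds follow, because $d_h(\tau')/d_h(\tau)$ is 1 when $\tau'=\tau$ and is always at most $S$.

For $\tau'\ne\tau$, choose $h$ with $d_h(\tau')=S\,d_h(\tau)$. A subtree of height $h-1$ has $S^{h-1}$ machines, so an $h$-block needs time $S\,d_h(\tau)$ on it. By confinement, it needs this time on the whole pool. A $q$-block contains $d_q(\tau)/d_h(\tau)$ such blocks in series, so it needs time $S\,d_q(\tau)\le Q$. Confinement extends this to the union of pools, and the series rule gives $SQ$ for the task. ∎

### 6.2 The recursive instance

A *color* is a nonempty subset of $\{1,2,3\}$. A *skeleton* $\Sigma$ is a DAG with one source and one sink, in which every arc is either *plain* or has a color. Some colored arcs are also marked as *metered*; these matter only in Section 6.4. The skeleton comes with integers $P\ge S$ and $W\le|\Sigma|$, where $|\Sigma|$ counts vertices and arcs. Every source-to-sink path must have exactly $P$ colored arcs and at most $3P/S$ plain arcs.

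Fix a depth $D$. The types are the words of $D$ colors, together with *meter types* $1,\dots,D$. Thus $q=O(D)$. Put
$$T_0=SQ,\qquad\lambda_\ell=ST_{\ell-1},\qquad T_\ell=P\lambda_\ell.$$
A word $\sigma$ over $\{1,2,3\}$ *hits* a word of colors $\pi$ of the same length if $\sigma_h\in\pi_h$ for every $h$. At level $\ell$ below, both words have length $D-\ell$.

**The jobs.** $G_0(\pi)$ is a task of type $\pi$. To form $G_\ell(\pi)$, make each skeleton vertex a job and each plain arc a precedence constraint. Replace each arc of color $\kappa$ by a *body* consisting of $S$ copies of $G_{\ell-1}(\pi\kappa)$ in series. If the arc is metered, its body continues with $2T_{\ell-1}/Q$ tasks of meter type $\ell$ in series.

**The network.** $X_0(\sigma)$ has one pool for each word type that $\sigma$ does not hit, at mutual distance $Q$. The network $X_\ell(\sigma)$ has three *branches* at mutual distance $\lambda_\ell$. Branch $j$ consists of the following parts, at mutual distance $T_{\ell-1}$:

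* one copy of $X_{\ell-1}(\sigma j)$ for each vertex and each arc of $\Sigma$;
* pools of meter type $\ell$: one for each metered arc if $j\in\{1,2\}$, and only $W$ if $j=3$.

The instance is $G_D$ on $X_D$, with empty words. The network is an HST, and $X_\ell$ has diameter at most $T_\ell/S$. The size of the instance and the time to build it are $(S|\Sigma|)^{O(D)}$.

Two machines are exchanged by an isometry if their pools have the same type and are reached through the same sequence of branches. This gives an equitable partition with $2^{O(D)}$ classes.

An *$\alpha$-labeling* gives each skeleton vertex a label in $\{1,2,3\}$, subject to three conditions.

1. The two ends of each colored arc have the same label. The arc is *hot* if this label lies in its color.
2. Every path has at most $\alpha P$ hot arcs.
3. The metered arcs with label 3 are covered by $W$ directed paths.

**Lemma 6.2 (Completeness).** If $\Sigma$ has an $\alpha$-labeling with $\alpha\le1$, then
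$$\mathrm{OPT}_{\rm nd}+\Delta=O(D\alpha^D+D^3/S)\,T_D.$$

*Proof.* Let $u_\ell T_\ell$ be the largest no-duplication optimum of $G_\ell(\pi)$ on $X_\ell(\sigma)$ over all $\sigma,\pi$. For $\ell<D$, define $f_\ell$ in the same way over the pairs in which $\sigma$ does not hit $\pi$. Lemma 6.1 gives $u_0\le4q$ and $f_0\le4q/S$.

Run each vertex and each body on its own copy of $X_{\ell-1}$, in the branch given by its label. Run meter tasks on the arc's own pool or, for label 3, on a pool reserved for its covering path. Arcs that share a pool are ordered by precedence, so they do not compete.

Apart from the $S$ copies of $G_{\ell-1}$, a colored arc costs $O(qT_{\ell-1})$ for communication and meter tasks. A plain arc costs $O(ST_{\ell-1})$. Along any path these costs total $O(q/S)T_\ell$.

Consider an arc with color $\kappa$ and label $j$. The word $\sigma j$ hits $\pi\kappa$ only if $\sigma$ hits $\pi$ and the arc is hot. Therefore
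$$f_\ell\le f_{\ell-1}+O(q/S),\qquad u_\ell\le\alpha u_{\ell-1}+f_{\ell-1}+O(q/S).$$
Solve these recurrences, using $q=O(D)$ and $\Delta\le T_D/S$. ∎

For soundness we will prove the following statement by induction, in the relevant model.

> $(*_\ell)$ If $\sigma$ hits $\pi$, then $G_\ell(\pi)$ needs time $T_\ell$ on $X_\ell(\sigma)$.

Lemma 6.1 gives $(*_0)$, and $(*_D)$ says that the optimum is at least $T_D$.

**Lemma 6.3 (Slow bodies).** Assume $(*_{\ell-1})$, and let $\sigma$ hit $\pi$. If the color $\kappa$ of an arc contains $j$, then its body in $G_\ell(\pi)$ needs time $\lambda_\ell$ on branch $j$ of $X_\ell(\sigma)$.

*Proof.* By $(*_{\ell-1})$, the DAG $G_{\ell-1}(\pi\kappa)$ needs time $T_{\ell-1}$ on each copy of $X_{\ell-1}(\sigma j)$. It contains $(PS)^{\ell-1}$ tasks of word types in series, so by Lemma 6.1 it also needs time $T_{\ell-1}$ on a meter pool. Apply confinement and then the series rule. ∎

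### 6.3 Schedules without duplication

We reduce from 3-colorability of a graph with $\nu$ vertices.

Each graph vertex $w$ has a *left grid* on the points $y\in\mathbb Z_{\ge0}^3$ with $\|y\|_1\le3S$. Its arcs are $y\to y+e_j$, with color $\{j\}$. The vertex also has a *right grid*, which is another copy with all arcs reversed. *Face $j$* of a grid consists of the points with $\|y\|_1=3S$ and $y_j\ge S$. The three faces cover all points with $\|y\|_1=3S$.

Say that $(w,j)$ *conflicts* with $(w',j')$ if $w=w'$ and $j\ne j'$, or if $ww'$ is an edge and $j=j'$. For each conflict, add plain arcs from all of face $j$ in the left grid of $w$ to all of face $j'$ in the right grid of $w'$. Add plain arcs from a source to the left origins, and from the right origins to a sink. This is a skeleton with $P=6S$, no metered arcs, and $W=0$.

**Lemma 6.4 (Gap without duplication).** If the graph is 3-colorable, the skeleton has a $5/6$-labeling. Otherwise $\mathrm{OPT}_{\rm nd}\ge T_D$.

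*Proof.* Given a proper coloring $\chi$, label both grids of $w$ with $\chi(w)$. A source-to-sink path uses one conflict, say between $(w,j)$ and $(w',j')$. Either $j\ne\chi(w)$ or $j'\ne\chi(w')$. In the corresponding grid, at least $S$ arcs of the path are not hot.

Now suppose that the graph is not 3-colorable. Assume $(*_{\ell-1})$, let $\sigma$ hit $\pi$, and take a no-duplication schedule of $G_\ell(\pi)$ on $X_\ell(\sigma)$.

Consider an arc of color $\{j\}$ with at least one end executed in branch $j$. Its ends complete at least $\lambda_\ell$ apart. If its body stays in branch $j$, this is Lemma 6.3. Otherwise some job of the body is at distance $\lambda_\ell$ from that end.

In the left grid of $w$, start at the origin, and move from $y$ to $y+e_j$ whenever $y$ is executed in branch $j$. After $3S$ steps this walk reaches some face $\chi(w)$. The same walk in the right grid, against the direction of the arcs, reaches a face $\chi'(w)$.

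Some $(w,\chi(w))$ conflicts with some $(w',\chi'(w'))$, since otherwise $\chi=\chi'$ would be a proper coloring. The two corresponding walks join into a path with $6S$ arcs that each take time at least $\lambda_\ell$. This proves $(*_\ell)$. ∎

*Proof of Theorem 3 without duplication.* Take $S=2^D$. Lemmas 6.2 and 6.4 give a gap of $2^{\Omega(D)}$ for large $D$. For constant $D$ the reduction runs in polynomial time. For $D=\lceil\log\nu\rceil$ it runs in quasi-polynomial time, with $\log N=O(D^2)$ and $K=2^{O(D)}$. This proves (a). ∎

### 6.4 Schedules with duplication

With duplication, a schedule can run a grid in all three branches. We therefore use the limited capacity of branch 3 to force a choice.

We use the following form of the PCP and parallel repetition theorems [ALMSS, Ra]. Regularity is obtained from the biregular game of [Fe] by cloning vertices.

> For every $S\ge2$, a 3SAT formula of size $\nu$ can be mapped in time $\nu^{O(\log S)}$ to a regular graph, an alphabet of size $S^{O(1)}$, and a nonempty set of allowed pairs of symbols on each edge. If the formula is satisfiable, some assignment of symbols satisfies all edges. Otherwise no assignment satisfies more than a $1/(100S^6)$ fraction.

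Let $W$ be the number of vertices. An *input* is a pair (vertex, symbol). A set of inputs *covers* an edge if it contains both members of one of its allowed pairs.

As in [Ko], in the unsatisfiable case no set of at most $WS^3$ inputs covers all edges. Indeed, in such a set at most $W/8$ vertices would have more than $8S^3$ symbols, and these vertices touch at most a quarter of the edges. Choosing at random among each vertex's symbols would satisfy, in expectation, a fraction at least $\frac34(8S^3)^{-2}>1/(100S^6)$.

Choose $z\ge1$, with $z=O(\log S)$, so that each edge has at most $2^z$ allowed pairs. Assume $S$ is large enough that $2z+1\le S$. The skeleton has the following pieces, joined by plain arcs.

* Each input that occurs in an allowed pair has a path of $S$ metered arcs of color $\{1,2\}$. The source precedes this path.
* Each edge has a complete binary tree of height $z$. Its leaves list the allowed pairs, with repetition. A leaf is a single vertex that follows the paths of its two inputs, and it is its own output.
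* Each internal tree node is a *gate* on the points $y\in\mathbb Z^2_{\ge0}$ with $\|y\|_1\le2S$. Arcs $y+e_1\to y$ have color $\{1,3\}$, and arcs $y+e_2\to y$ have color $\{2\}$. The origin is the output. For $j\in\{1,2\}$, the output of child $j$ precedes all points with $\|y\|_1=2S$ and $y_j\ge S$.
* The outputs of the roots precede the sink.

Here $P=(2z+1)S$, and each source-to-sink path has $z+3\le3P/S$ plain arcs.

**Lemma 6.5 (Gap with duplication).** If the formula is satisfiable, the skeleton has a $\frac{2z}{2z+1}$-labeling. Otherwise $\mathrm{OPT}\ge T_D$.

*Proof.* Given an assignment satisfying all edges, label the paths of its $W$ inputs with 3. Call a leaf *true* if the assignment contains both its inputs, and call a gate true if it has a true child. Label each true gate with the index of a true child. Give everything else label 1.

A path to an output at height $h$ has $(2h+1)S$ colored arcs. We claim that at most $2hS$ are hot if the node is true. This holds at leaves. At a true gate with label $j$, a path arriving from child $j$ has at most $2(h-1)S+2S$ hot arcs. A path arriving from the other child enters at a point with $y_j\le S$, so it has at most $(2h-1)S+S$ hot arcs. All roots are true, which proves the first statement.

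Now suppose that the formula is unsatisfiable. Assume $(*_{\ell-1})$, let $\sigma$ hit $\pi$, and suppose that some schedule of $G_\ell(\pi)$ on $X_\ell(\sigma)$ has makespan below $T_\ell$. Call a metered arc *cheap* if the first completion times of its ends differ by less than $\lambda_\ell$.

*Few arcs are cheap.* For a cheap arc, Lemma 4.2 extracts a schedule of its body that is shorter than $\lambda_\ell$ and lies in one branch. By Lemma 6.3 this is branch 3.

Let $d$ be the value of $d_q$ for meter type $\ell$. The meter tasks at the end of the body consist of $2T_{\ell-1}/d$ $q$-blocks in series. Within the extracted schedule, apply Lemma 4.2 to each block and the job just before it. This gives disjoint time windows of total length less than $ST_{\ell-1}$. So more than $T_{\ell-1}/d$ blocks have a window shorter than $Sd\le Q$.

Each such block is executed within a single pool, which has meter type $\ell$ by Lemma 6.1. Each has at least $S^qd$ jobs. The $W$ pools of that type in branch 3 therefore spend at least $S^qT_{\ell-1}$ units of work on the arc. Their total capacity is $WS^qT_\ell$. Hence at most $WPS\le WS^3$ arcs are cheap.

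It follows that the inputs whose paths contain a cheap arc leave some edge uncovered. In the tree of that edge, each leaf follows a path with no cheap arc. So every copy of every leaf completes no earlier than $S\lambda_\ell$.

*Gates are slow.* Suppose that a copy of the head of a colored arc completes at time $s$, in a branch $j$ belonging to the arc's color. If a body job in its cone lies outside branch $j$, that copy completes by time $s-\lambda_\ell$. Otherwise the cone schedules the body in branch $j$, and by Lemma 6.3 some copy of a body job starts by time $s-\lambda_\ell$. In both cases a copy of the arc's tail completes by time $s-\lambda_\ell$.

At a gate point with $\|y\|_1<2S$, every branch belongs to the color of an incoming arc. Starting from any copy of the output, we can therefore take $2S$ such backward steps. So this copy completes at least $2S\lambda_\ell$ after some copy of a child's output.

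The root of the uncovered edge thus completes no earlier than $(2z+1)S\lambda_\ell=T_\ell$. This contradiction proves $(*_\ell)$. ∎

*Proof of Theorem 3 with duplication.* Take $D=\lceil(2z+1)\ln S\rceil=O(\log^2S)$. Lemmas 6.2 and 6.5 give a gap of $\Omega(S/\log^6S)$, with $\log N=O(\log^3S\cdot\log\nu)$. Constant $S$ gives NP-hardness for every constant factor. For $\log S=\lceil(\log\nu)^{1/\delta}\rceil$, the reduction is quasi-polynomial and the gap is $2^{\Omega((\log N)^{1/(3+\delta)})}$. This proves (b). ∎

## 7 Bounding the duplication advantage

*Proof of Theorem 4.* The upper bound follows from Theorem 1.

For the lower bound, apply the construction of Section 6.3 to the complete graph on four vertices, with $S=2^D$. Then $\log N=O(D^2)$, and $\mathrm{OPT}_{\rm nd}\ge T_D$ by Lemma 6.4.

With duplication, run every left grid in all three branches and every right grid in branch 1. Each face point $y$ of a left grid has a coordinate $y_j\le S$. Let its successors use the copy in branch $j$. Every dependency path then has at most $S+3S=\frac23P$ hot arcs.

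The recurrences in the proof of Lemma 6.2 therefore hold for schedules with duplication, with $\alpha=2/3$. They give $\mathrm{OPT}+\Delta\le2^{-\Omega(D)}T_D$. ∎

## 8 Open Problems

Our $2^{\tilde O(\sqrt{\log N})}$ guarantee takes quasi-polynomial time. Can it be achieved in polynomial time? With duplication, our bounds place the exponent of $\log N$ between $1/3$ and $1/2$, and we do not know which is correct. We have not optimized the exponents in Theorem 2, and the best ratio for regular hierarchies remains open. Finally, our model accounts only for latency, and it would be useful to include limits on link bandwidth.
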